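# Minimum cuts and the number of words of minimum length in an automorphic orbit

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose that no automorphism of the free group $F_n$ shortens the cyclic word $u$, and write $N(u)$ for the number of automorphic images of $u$ of length $|u|$. D. Lee proved that $N(u)=O(|u|^{2n-3})$ when the generators occurring in $u$ have pairwise different frequencies. We give a short proof by induction on the rank, with minimum cuts in place of chains of Whitehead automorphisms. The assumption on frequencies is not needed, so the conjecture of Myasnikov and Shpilrain follows in full. We also verify that the exponent is sharp.

## 1. Introduction

Let $F_n$, $n\ge 2$, be free with basis $x_1,\dots,x_n$. Its *letters* are the elements $x_i^{\pm1}$. A *cyclic word* $u$ is a cyclically reduced word read up to rotation, and $|u|$ is its length. Call $u$ *minimal* if no automorphism shortens it. For such $u$, let $N(u)$ be the number of minimal cyclic words in its automorphic orbit. Our subject is a conjecture of Myasnikov–Shpilrain [15], stated for cyclic words as in [14].

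**Conjecture.** *For fixed $n$, one has $N(u)=O(|u|^{2n-3})$.*

The second stage of Whitehead's algorithm [17] searches through these $N(u)$ words, so the conjecture controls its running time. In rank two, a polynomial bound is proved in [15], and the exact bound $8|u|-40$ for $|u|\ge9$ comes from Khan [11] and Cooper–Rowland [2]. For generic words, $N(u)$ is bounded in terms of $n$, by Kapovich–Schupp–Shpilrain [10]. In arbitrary rank, Lee obtained first a polynomial bound [13] and then the exponent $2n-3$ [14], both under the following assumption.

**Hypothesis 1.1.** *(i) The word $u$ is minimal. (ii) Among the generators occurring in $u$, the number of occurrences of $x_i^{\pm1}$ increases strictly with $i$.*

Lee's argument rearranges a chain of Whitehead automorphisms into a prescribed order, through a long case analysis and a double induction, and then counts the rearranged chains. We use neither such chains nor peak reduction, and condition (ii) plays no part.

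**Theorem 1.2.** *There is a constant $C_n$ such that $N(u)\le C_n(|u|+1)^{2n-3}$ for every minimal cyclic word $u$ in $F_n$. In particular, this holds under Hypothesis 1.1.*

Lee [14] also showed that the exponent is sharp. We include a proof using a variant of Lee's examples.

**Theorem 1.3.** *For each $\ell\ge 2n-1$ there is a cyclic word $u$ of length $\ell+2(n-1)^2$ that satisfies Hypothesis 1.1 and has $N(u)\ge\binom{\ell-1}{2n-3}$.*

By [15, Proposition 3.1], Theorem 1.2 has the following consequence.

**Corollary 1.4.** *In each fixed rank, Whitehead's algorithm runs in polynomial time.*

We know of no earlier proof of Theorem 1.2 without condition (ii) for $n\ge3$. We do not revisit the exact constant in rank two.

The idea is to cut the word along a free splitting that it crosses as few times as possible. Every minimal basis is compatible with such a splitting (Lemma 2.2), and up to symmetry there are boundedly many of them (Lemma 2.5). Cutting lowers the rank and leaves two loose ends, each with $O(|u|)$ possible positions (Lemma 2.3). Section 2 contains these lemmas, and Sections 3 and 4 prove the theorems. The upper bound assumes only standard facts about free products, trees and arcs on surfaces.

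Several ideas are borrowed. Lemma 2.1 consists of the uncrossing arguments of Gomory–Hu [9] and Dinits–Karzanov–Lomonosov [4]. For such arguments in infinite graphs see [6, 7], and for cut sets associated with words see [1]. The description of Whitehead moves by blowing up and collapsing is from Culler–Vogtmann [3]. Lemma 2.3 adapts the three-star argument of Dinitz–Vainshtein [5]. Enclosing crossing splittings in a surface, as in Lemma 2.5, is a theme of JSJ theory [8]. Treating the two ends of a letter separately already occurs in [14, Lemma 2.2].

Since cutting a word produces a graph, the induction needs a more general setting. Let $F$ be a free group of finite rank $n\ge1$.

**Definition 1.5.** A *network* over $F$ is a graph $\Gamma$, with vertex set $V\neq\emptyset$, on which $F$ acts freely with finite quotient graph $G$. A *splitting* is a nontrivial simplicial tree without leaves on which $F$ acts with finite quotient, no inversions and trivial edge stabilizers. A *placement* is an equivariant map $f$ from $V$ to the vertices of a splitting. We think of an edge $xy$ of $\Gamma$ as running along the geodesic $[f(x),f(y)]$. The *length* $\|f\|$ is the total length of these geodesics, taking one for each edge of $G$.

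A placement in the Cayley tree of an ordered basis labels the oriented edges of $G$ by reduced words in $x_1,\dots,x_n$. Let $L=L(\Gamma)$ be the least length of a placement in any Cayley tree. Placements in Cayley trees that attain $L$, and their labellings, are *minimal*.

Let $P$ be a set of vertices of $G$. Two labellings are *homotopic rel $P$* if one is obtained from the other by replacing the label $\lambda$ of each edge from $p$ to $q$ by $z_p^{-1}\lambda z_q$, for elements $z_p\in F_n$ with $z_p=1$ on $P$. This amounts to changing the placement, in the same tree, away from the lifts of $P$. Let $N(\Gamma,P)$ be the number of classes of minimal labellings under this relation, and put $N(\Gamma)=N(\Gamma,\emptyset)$.

A *symmetry* is an automorphism $\phi$ of $F$ that agrees with some inner automorphism on the stabilizer of each component of $\Gamma$. There is then an automorphism $\psi$ of $\Gamma$, covering the identity of $G$, with $\psi(gx)=\phi(g)\psi(x)$. Twisting a splitting by $\phi$ and replacing $f$ by $f\psi$ changes neither lengths nor labellings.

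**Example 1.6.** Let $u$ be minimal. Take $V=F_n$ and join each $g$ to $gu$. Then $G$ is a loop, its labels are the automorphic images of $u$, and homotopy is conjugacy. Thus $L=|u|$ and $N(\Gamma)=N(u)$.

**Example 1.7.** Cutting $x_1^2x_2^\ell$ at both occurrences of $x_1$ leaves two edges, labelled $1$ and $x_2^\ell$, from a vertex $p$ to a vertex $q$. Sliding $q$ gives the minimal labellings $(x_2^{-a},x_2^{\ell-a})$, $0\le a\le\ell$. These reassemble to the words $x_1x_2^{-a}x_1x_2^{\ell-a}$.

## 2. Preliminary Lemmas

Fix a network $\Gamma$. For $X\subseteq V$, let $\delta X$ be the set of edges with exactly one end in $X$. The *weight* of $X$ is $c(X)=|\delta X|$. Call $X$ a *cut* if, for all $x,y\in V$, only finitely many $g\in F$ put exactly one of $gx,gy$ in $X$. Cuts have finite weight and form a Boolean algebra. Counting edges gives

$$c(X\cap Y)+c(X\cup Y)=c(X)+c(Y)-2e(X\setminus Y,\;Y\setminus X),\tag{2.1}$$

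where $e(\cdot,\cdot)$ is the number of edges joining two sets.

Two cuts are *equivalent* if they differ by a finite set. A cut is *tight* if it has least weight in its class, and *essential* if it and its complement are infinite. Let $k$ be the least weight of an essential cut. Essential cuts of weight $k$ are *light*; they are tight. Two cuts *cross* if the four *quadrants* into which they divide $V$ are infinite.

Let $f$ be a placement in $T$. An edge divides $T$ into two half-trees, whose preimages are its *branches*. These are essential cuts, because edge stabilizers are trivial and $T$ has no leaves. Their classes do not depend on $f$. The sum of their weights, one for each orbit of edges, is $\|f\|$. The branches *at* a vertex, or *off* a subtree, are those of the adjacent edges that point away from it.

A *light splitting* is a splitting with one orbit of edges that admits a placement with light branches. We use the standard fact that a splitting with one orbit of edges is determined by the class of one branch [16, §2].

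For a vertex $w$ of $T$, with stabilizer $H_w$, form $\Gamma_w$ by contracting each branch at $w$ to a point, called a *terminal*, and discarding the edges inside it. The other vertices of $\Gamma_w$ form the *fibre* $f^{-1}(w)$. If $H_w\ne1$, then $\Gamma_w$ is a network over $H_w$. Otherwise it is a finite graph.

Given an equivariant map from the vertices of $\Gamma_w$ to an $H_w$-tree, we can *blow up* $w$ and its translates into copies of that tree. The map tells us where to put the fibre and where to reattach the edges. Old edges keep their branches, and new edges have the weights computed in $\Gamma_w$.

In particular, let $A$ be a finite vertex set of $\Gamma_w$ that contains some but not all terminals and is disjoint from its nontrivial $H_w$-translates. We can *pull out* $A$, using a star with one leaf for each translate. This creates one new orbit of edges, of weight $c(A)$.

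**Lemma 2.1.** *(i) Let $X,B$ be cuts. If $c(B\cap X)\ge c(B)$, then $c(X\cup B)\le c(X)$. If $c(B\setminus X)\ge c(B)$, then $c(X\setminus B)\le c(X)$.*

*(ii) Let $X,Y$ be crossing light cuts. The quadrants are light, adjacent quadrants are joined by $k/2$ edges, and opposite quadrants by none. Thus half of $\delta X$ lies inside $Y$ and half outside. These halves are unchanged if $Y$ is replaced by a light cut $Y'$ that crosses $X$ and either contains $Y$ or is equivalent to $Y$.*

*Proof.* For (i), apply (2.1) to $B$ and $X$, or to $B$ and $V\setminus X$.

For (ii), each quadrant has weight at least $k$. Applying (2.1) to $X,Y$ and to $X,V\setminus Y$ shows that each has weight $k$ and that opposite quadrants are not joined. Together with $c(X)=k$, this forces the four remaining edge counts to be $k/2$. If $Y\subseteq Y'$, the two inside halves are nested and have equal size. If $Y'$ is equivalent to $Y$, then $Y\cap Y'$ is light by (2.1), and we compare both with it. ∎

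If $B$ is a tight branch and $B\setminus X$ or $B\cap X$ is finite, we can replace $X$ by $X\cup B$ or $X\setminus B$, respectively. We call this *tidying $X$ along $B$*. By (i), it does not increase the weight.

**Lemma 2.2.** *Let $f$ be a minimal placement in a Cayley tree $T$.*

*(i) Every branch is tight.*

*(ii) Either some edge of $T$ is light, or $T$ has a blow-up whose quotient consists of two roses joined by a light edge. In both cases, collapsing the other orbits of edges gives a light splitting.*

*Proof.* Write $B(g,a)$ for the branch at the vertex $g$ in the direction of the letter $a$, and $\ell_a$ for its weight. Call a cut *local at $g$* if it comes from a vertex set of $\Gamma_g$. For a local cut $A$,

$$B(g,a)\subseteq A\ \text{ and }\ B(g,a^{-1})\cap A=\emptyset\quad\Longrightarrow\quad c(A)\ge\ell_a.\tag{2.2}$$

Indeed, pulling out $A$ and collapsing the $a$-edges gives a placement of length $L+c(A)-\ell_a$ in another Cayley tree.

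Let $X$ be any cut. Apply the definition of a cut to the finitely many orbits of pairs with equal or adjacent images. This gives a finite subtree $D$ such that each branch off $D$ lies inside or outside $X$. Say that $X$ *contains the ray* $(g,a)$ if it contains the fibres over $ga^j$ for all large $j$.

*Claim.* For every $g$ there is a local cut at $g$, of weight at most $c(X)$, that contains $B(g,a)$ exactly when $X$ contains the ray $(g,a)$.

We may assume $g\in D$. Suppose that $g'\ne g$ is a leaf of $D$, with neighbour $g'b^{-1}$, and put $B=B(g'b^{-1},b)$. Both $B\cap X$ and $B\setminus X$ are local at $g'$ and miss $B(g',b^{-1})$. The one containing $B(g',b)$ has weight at least $c(B)$, by (2.2). By Lemma 2.1(i), we can move all of $B$ to the side of $X$ containing $B(g',b)$ without increasing the weight. A ray $(g,a)$ that enters $B$ continues into $B(g',b)$, so it stays on the same side. We may now delete $g'$ from $D$. Repeating this proves the claim.

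If $X$ is equivalent to $B(g,a)$, the claim and (2.2) give $c(X)\ge\ell_a$. This proves (i).

Now let $X$ be light. It contains some rays but not all. The rays $(g,a)$ and $(ga,a)$ lie on the same side and $T$ is connected, so some vertex has rays on both sides. The claim gives a light local cut $A$ there. If $A$ separates the branches of some $a$ and $a^{-1}$, then $\ell_a=k$ by (2.2). Otherwise pulling out $A$ gives two roses joined by a light edge. ∎

**Lemma 2.3.** *If $|P|$ is $1$ or $2$, then $N(\Gamma,P)\le(6L+1)^{|P|}N(\Gamma)$. If $F$ has rank one, the exponent can be lowered to $|P|-1$.*

*Proof.* The minimal labellings in one homotopy class come from minimal placements in one Cayley tree $T$. Their classes rel $P$ are determined by the position of one lift of each vertex of $P$.

Let $p$ be such a lift, $\Delta$ its component in $\Gamma$, and $K$ the stabilizer of $\Delta$. If $K=1$, minimal placements are constant on $\Delta$, and there is nothing to count. So assume that $K\neq1$. Let $J$ be the set of values $f(p)$, over all minimal placements $f$ in $T$.

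We first show that $J$ lies on a geodesic. Otherwise there are minimal placements $f_1,f_2,f_3$ and disjoint half-trees $T_1,T_2,T_3$ with $f_i(p)\in T_i$. The cuts $X_i=f_i^{-1}(T_i)$ are tight by Lemma 2.2, and their pairwise intersections are finite. Let $X_i'$ be the part of $X_i$ outside the other two. Checking the contribution of each edge gives

$$c(X_1\cap X_2\cap X_3)+\sum_i c(X_i')\le\sum_i c(X_i).$$

Tightness gives $c(X_i')\ge c(X_i)$. Hence $p$ lies in a finite set of weight zero, although $\Delta$ is infinite. This is a contradiction.

If $z$ centralizes $K$, we can replace $f$ by $zf$ on $\Delta$, and equivariantly on its translates, without changing the labelling. So we need only count $J$ modulo this centralizer. In rank one this leaves a single position.

In general, a spanning tree in the image of $\Delta$ gives generators of $K$ represented by loops that use each edge of $G$ at most twice. Each generator moves every point of $J$ at most $2L$. A nontrivial generator therefore has translation length at most $2L$, and $J$ lies within $L$ of its axis.

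If $K$ is cyclic, $J$ is invariant under such a generator. It therefore lies on the axis and has at most $2L$ orbits. If $K$ is not cyclic, two generators fail to commute. Their axes overlap in less than the sum of their translation lengths, since otherwise a commutator would fix a vertex. Hence $J$ has diameter less than $6L$. In both cases there are at most $6L$ positions for $p$.

A second vertex of $P$ in another component of $G$ is treated independently. If it is in the same component, join the two by an embedded path, and lift this to a path from $p$ to a vertex $q$. Then $f(q)$ lies on a fixed geodesic and within $L$ of $f(p)$. This leaves at most $2L+1$ positions. ∎

It remains to count light splittings. There may be infinitely many: if $u$ is the boundary word of a surface, every essential arc gives one. We show that arcs account for all but boundedly many.

For the next lemma, assume that $n\ge2$, that $k>0$, and that $\Gamma$ has no finite component. A *natural edge* of a splitting is a maximal path whose interior vertices have valence two. By Euler characteristic, there are at most $3n-3$ orbits of natural edges.

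Consider placements in which all branches are light and every vertex of valence two has nonempty fibre. They exist by Lemma 2.2, and they have at most $3n-3+|V/F|$ orbits of edges. Fix one, $(T,f)$, with as many orbits of edges as possible. At every vertex $w$ it has two properties.

* **(M1)** If $H_w\neq1$, every cut of $\Gamma_w$ of weight $k$ is finite or cofinite. Otherwise Lemma 2.2, applied to $\Gamma_w$, would supply a further blow-up.
* **(M2)** If a set of weight $k$ can be pulled out at $w$, then it or its complement is a single terminal.

**Lemma 2.4.** *Let $Y$ be a light branch of a placement in a light splitting. Either $Y$ is equivalent to a branch of $f$, or the edges of $T$ whose branches cross $Y$ form a finite path $\pi$. In the latter case, tidying along the branches off $\pi$ gives an equivalent light cut $Y^*$, and no edge of $\delta Y^*$ meets the interior of $\pi$. Each vertex $w$ of $\pi$ has one of three types.*

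*(a) It has valence two.*

*(b) It has valence three and empty fibre, and any two of its branches are joined by $k/2$ edges.*

*(c) Its crossed branches are $B$ and $hB$, where $1\ne h\in H_w$, and $B$ is joined to each of $hB$ and $h^{-1}B$ by $k/2$ edges.*

*Each end of $\pi$ has type (b), and $Y^*$ separates its two uncrossed branches. At an interior vertex of type (b) or (c), the edges joining the crossed branches lie on one side of $Y^*$, while the fibre and all other branches lie on the other.*

*Proof.* If a branch $B$ contains no edge of $\delta Y$, then $c(B\cap Y)+c(B\setminus Y)=k$. One of these sets is essential, so the other has weight zero. It is then finite, and hence empty. So there is a finite subtree $D$ such that every branch off $D$ lies on one side of $Y$.

The crossed edges lie in $D$, and an edge between two crossed edges is crossed. By Lemma 2.1(ii), a crossed branch contains $k/2$ edges of $\delta Y$, so no three crossed branches are pairwise disjoint. Thus the crossed edges form a path $\pi$. If there are none, orient each edge of $D$ away from a branch that lies, up to a finite set, on one side of $Y$, and let $\pi$ be a sink.

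In either case we can tidy along the branches off $\pi$, and only finitely many need attention. If $\pi$ has an edge, the outward branches of its first and last edges each contain $k/2$ edges of $\delta Y^*$. These are all the edges of $\delta Y^*$.

Fix $w\in\pi$. Apart from its crossed terminals, $\Gamma_w$ consists of a set $U$ inside $Y^*$ and a set $U'$ outside. Put $A=U\cup\{b\}$, where $b$ is a crossed terminal, or $A=U$ if there is none. Then $c(A)=k$. This is clear if nothing is crossed, and follows from Lemma 2.1(ii) at an end of $\pi$. If there is a second crossed terminal $b'$, then $\delta A$ consists of the half of $\delta\{b\}$ outside $Y^*$ and the half of $\delta\{b'\}$ inside it.

We check that $A$ can be pulled out. This is immediate if $H_w=1$. Otherwise (M1) lets us assume that $U$ is finite, after replacing $Y$ by its complement. Let $\Theta$ be the set of terminals whose branches meet $Y$ in an infinite set. It is finite and nonempty. For $1\neq h\in H_w$, the sets $Y$ and $hY$ are branches of one placement, so one of their quadrants is empty. They do not cover $V$, because $\Theta$ is finite. Neither contains the other, because $h\Theta\ne\Theta$. Thus $Y\cap hY=\emptyset$. Each element of $U$ lies in $Y$ (up to a finite set, in the case of a terminal), and $b\in\Theta$. It follows that $A\cap hA=\emptyset$.

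By (M2), $A$ or its complement is a single terminal. If nothing is crossed, this says that $Y$ is equivalent to a branch of $f$.

At an end of $\pi$, both $U$ and $U'$ are nonempty. So $U'$ is a single terminal, which forces $H_w=1$. By symmetry $U$ is a single terminal too. This is type (b), the edge counts following because all three terminals have weight $k$.

At an interior vertex, one of $U,U'$ is empty, say $U$. Then $b$ and $b'$ are joined by $k/2$ edges inside $Y^*$. If there is no third terminal, we have type (a). Otherwise $c(\{b,b'\})=k$. By (M2), either $U'$ is a single terminal, giving type (b), or $\{b,b'\}$ meets a nontrivial translate. In the latter case $b'=hb$, and translating by $h^{-1}$ gives type (c). ∎

**Lemma 2.5.** *For any network over a free group of rank $n\ge2$, the number of light splittings up to symmetry is bounded in terms of $n$.*

*Proof.* Suppose first that $k=0$. In a light splitting, the stabilizer of each component of $\Gamma$ fixes a vertex. Let $F=A_1*\dots*A_m*F'$ be the Grushko decomposition relative to these stabilizers. Each $A_i$ fixes a vertex, and by Kurosh's theorem each vertex group is a free product of conjugates of some $A_i$ and a free group. There are boundedly many ways to distribute the $A_i$ and the rank of $F'$ over a graph with one edge. Two splittings with the same distribution differ by an automorphism that acts by conjugation on each $A_i$, and this is a symmetry.

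Now let $k>0$. Finite components affect neither the light splittings nor the symmetries, so discard them, and fix $(T,f)$ as above. At most $3n-3$ light splittings have branches equivalent to branches of $f$. Let $S$ be any other, and fix a light placement in $S$.

*The surface.* Represent $T/F$ by a graph of spaces, with a rose (possibly a point) for each vertex group and an interval for each natural edge. Thicken its universal cover equivariantly as follows.

* Each natural edge crossed by a branch of $S$ becomes a rectangle.
* An endpoint of type (b) becomes a hexagon. Three alternate sides receive the three natural edges, and the other three sides are called *corners*. An unthickened edge is attached at a single point, called a *foot*.
* At an endpoint of type (c), the rectangles of the branches $h^jB$, $j\in\mathbb Z$, are attached in order along one side of an infinite strip. The gaps between them are also called *corners*. The other side of the strip is attached to the vertex space along the $h$-periodic path through the original attaching points. The strip covers an annulus.

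Each corner lies between two branches and stands for the $k/2$ edges joining them. Let $Y$ be a branch of $S$ crossing a given natural edge. By Lemma 2.4, at each end of the rectangle one adjacent corner has its edges inside $Y^*$ and the other has them outside. Attach the rectangle so that one long side joins the inside corners and the other joins the outside corners. Any two branches of $S$ are nested after taking suitable complements, so by Lemma 2.1(ii) this rule does not depend on $Y$.

Call the result $\widetilde Z$. Its quotient $Z$ has fundamental group $F$. The rectangles, hexagons and annuli form a compact surface $\Sigma$, possibly nonorientable, attached to the rest of $Z$ only at the feet and along the inner circles of the annuli. Each natural edge is either left alone or thickened in one of two ways. So at most $3^{3n-3}$ spaces $Z$ arise as $S$ varies.

*The symmetries.* There is an equivariant map $\Gamma\to\widetilde Z$ that avoids the interior of the surface. To construct it, choose a crossing cut $Y^*$ for each rectangle, equivariantly. No edge of $\delta Y^*$ meets the interior of the corresponding natural edge. So the vertices and edges of $\Gamma$ there can be put on the two long sides according to their side of $Y^*$. In a hexagon or strip, send each edge along the corner that stands for it, continuing to a foot where necessary. Elsewhere follow $f$ through the unthickened edges and vertex spaces. The attaching rule makes these paths join up.

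A homeomorphism of $\Sigma$ that fixes $\partial\Sigma$ pointwise therefore extends to a homeomorphism of $Z$ that fixes the image of $G$. It induces a symmetry.

*The arc.* Given a branch $Y$ of $S$, draw an arc $\alpha$ through the rectangles of its path $\pi$. At each end, let $\alpha$ cross the last hexagon to the opposite corner. By the last two sentences of Lemma 2.4, the partition of $V$ defined by $\alpha$ is equivalent to $Y$.

Remove the feet from $\Sigma$ and choose a hyperbolic metric with geodesic boundary and with cusps at the feet. This is possible because each hexagon and annulus contributes $-1$ to the Euler characteristic of the double. Since $Y$ crosses a branch of $f$, the arc $\alpha$ is not homotopic into the boundary or into a cusp. We may therefore replace it by the homotopic geodesic perpendicular to the boundary.

If two distinct translates of $\alpha$ met, they would end on four different boundary lines. Each of the four regions between them would reach a foot or be unbounded in $\widetilde Z$. The corresponding branches of $S$ would then cross, which is impossible. So $\alpha$ projects to an embedded arc, and $S$ is the splitting dual to it.

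Up to isotopies keeping the endpoints off the feet and homeomorphisms fixing the boundary, $\Sigma$ has only finitely many embedded arcs. This follows by cutting along an arc and applying the classification of surfaces. Since $\Sigma$ has at most $3n-3$ rectangles, their number is bounded in terms of $n$. ∎

## 3. Proof of Theorem 1.2

By Example 1.6, it suffices to prove

$$N(\Gamma)\le C_n(L+1)^{2n-3}$$

for every network over a free group of rank $n\ge2$. We use induction on $n$. In rank one there are only two bases, so $N\le2$. Thus Lemma 2.3 and the induction hypothesis give

$$N(\Gamma',P)=O\big((L+1)^{2m-3+|P|}\big)\tag{3.1}$$

whenever $\Gamma'$ is a network over a group of rank $1\le m<n$, $L(\Gamma')\le L$ and $|P|\in\{1,2\}$. The implied constants depend only on $n$.

Choose one light splitting $S$ from each symmetry class, and a light placement $f_S$ in each. The networks $\Gamma_w$ below are those of $f_S$, and $w$ runs over the one or two orbits of vertices of $S$.

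Let $f$ be a minimal placement in a Cayley tree $T$. Let $(\hat T,\hat f)$ be $(T,f)$ itself or its blow-up, according to the two cases of Lemma 2.2(ii). After applying a symmetry, which does not change the labelling, we may assume that $\hat T$ collapses onto one of the chosen $S$. The preimage $T_w$ of a vertex $w$ is a Cayley tree of $H_w$.

Define $f'(x)$ to be the vertex of $T_{f_S(x)}$ nearest to $\hat f(x)$. For an edge of $T_w$, its branch under $f'$ is obtained from its branch under $\hat f$ by tidying along the branches of $f_S$ at $w$. This is a finite change, so the weight does not increase. The edges that survive in $S$ have weight $k$ both before and after. Hence $f'$ also gives a minimal placement in $T$, with labelling homotopic to that of $f$.

Now $f'$ is a blow-up of $f_S$ by placements $f_w$ of $\Gamma_w$ in $T_w$. In the two cases we have

$$L=k+\|f_w\|\qquad\text{or}\qquad L=\|f_{w_1}\|+\|f_{w_2}\|.$$

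Any other placements of the $\Gamma_w$ in Cayley trees could be substituted for the $f_w$. After collapsing the joining edge in the second case, they would give a placement of $\Gamma$ in a Cayley tree, with length given by the same expression. So each $f_w$ is minimal, and $L(\Gamma_w)\le L$.

The label of an edge of $G$ is a product of labels of edges of the graphs $\Gamma_w/H_w$, with the remaining basis letter or its inverse inserted between them in the first case. The pattern of this product depends only on $f_S$. Let $P_w$ be the set of orbits of terminals of $\Gamma_w$. Up to permuting and inverting the generators, the homotopy class of our labelling is then determined by $S$ and the classes rel $P_w$ of the labellings given by the $f_w$. Therefore

$$N(\Gamma)\le 2^n n!\sum_S\prod_w N(\Gamma_w,P_w).$$

If $S/F$ is a loop, there is one factor, with rank $n-1$ and $|P_w|=2$. By (3.1) it is $O((L+1)^{2n-3})$. Otherwise there are two factors, with positive ranks adding up to $n$ and with $|P_w|=1$. Their product is $O((L+1)^{2n-4})$. By Lemma 2.5, the number of summands is bounded in terms of $n$. ∎

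## 4. Proof of Theorem 1.3

Put $t=x_n$. For positive integers $a_1,b_1,\dots,a_{n-1},b_{n-1}$ with sum $\ell$, consider

$$u=\prod_{i=1}^{n-1}x_i\,t^{-a_i}x_i\,(t\,x_i^{-1}t\,x_i)^{i-1}\,t^{b_i}.$$

These are $\binom{\ell-1}{2n-3}$ distinct cyclic words of length $\ell+2(n-1)^2$. The automorphism $x_i\mapsto x_it$ transfers one unit from $a_i$ to $b_i$. The automorphism $x_i\mapsto tx_i$ transfers one unit from $a_i$ to $b_{i-1}$, with indices modulo $n-1$. So all these words lie in one orbit.

The letters $x_i^{\pm1}$ occur $2i$ times for $i<n$, and $t^{\pm1}$ occurs at least $\ell>2n-2$ times. Thus Hypothesis 1.1(ii) holds.

The Whitehead graph of a cyclic word has the letters as vertices, and an edge joining $y$ to $z^{-1}$ for each cyclic subword $yz$. By Whitehead's theorem [17] and Menger's theorem, the word is minimal if and only if every letter $a$ is joined to $a^{-1}$ by $\deg a$ edge-disjoint paths (see [12]).

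For our words, each of $x_i^{\pm1}$ is joined to each of $t^{\pm1}$ by exactly $i$ edges, and all other edges join $t$ to $t^{-1}$. The required paths can therefore be chosen of length at most two. Hence all these words are minimal. ∎
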